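\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\p{\partial}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\ve{\varepsilon}
\def\la{\lambda}
\def\ddb{\sqrt{-1}\,\partial\bar\partial}
\def\cL{\mathcal{L}}
\def\cF{\mathcal{F}}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rmk}[theo]{Remark}

\begin{document}
\title[Smoothing by complex Hessian flows]
{Smoothing of singular data by complex Hessian flows on compact Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the complex Hessian flow on a compact Hermitian manifold with singular initial data, and more generally the flows whose operator dominates the determinant. We prove that at positive time all derivatives of a solution are controlled by its sup norm. As an application, an admissible potential $u_0$ is smoothed instantly if and only if $e^{-u_0}$ lies in $L^p$ for every finite $p$. For an arbitrary admissible potential we determine the exact time at which the flow becomes smooth.
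\end{abstract}

\maketitle

\section{Introduction}
Throughout the paper $M$ is a compact connected complex manifold of dimension $n\geq 2$, $\omega$ is a Hermitian metric and $\chi$ is a smooth real $(1,1)$ form. Neither form needs to be closed. For a function $u$ we write
\[
\chi_u=\chi+\ddb u,\qquad \triangle u=\operatorname{tr}_\omega(\ddb u),\qquad \dot u=\frac{\p u}{\p t}.
\]
Let $\sigma_m$ be the elementary symmetric functions on $\R^n$ and let $\Gamma_m=\{\sigma_1>0,\dots,\sigma_m>0\}$. Let $\Gamma$ be an open symmetric convex cone with $\Gamma_n\subset\Gamma\subset\Gamma_1$. Let $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ be symmetric, concave and homogeneous of degree one, with $f>0$ and $f_i=\p f/\p\la_i>0$ in $\Gamma$, and $f=0$ on $\p\Gamma$. We also assume that, for some $\gamma>0$,
\begin{equation}\label{E-det}
f(\la)\geq\gamma(\la_1\cdots\la_n)^{1/n}\quad\text{for }\la\in\Gamma_n.
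\end{equation}
This is the structure condition of Guo-Phong-Tong \cite{GPT}. The main examples are the Hessian operators $\sigma_m^{1/m}$ on $\Gamma_m$. The geometric mean of the sums $\la_{i_1}+\cdots+\la_{i_k}$ is another; for $k=n-1$ it is the Monge-Amp\`ere operator for $(n-1)$-plurisubharmonic functions.

For a real $(1,1)$ form $\alpha$, the expressions $\alpha\in\Gamma$ and $f(\alpha)$ refer to its eigenvalues with respect to $\omega$. We assume $\chi\in\Gamma$, and we call a smooth function $u$ \emph{admissible} if $\chi_u\in\Gamma$. Given $\psi\in C^\infty(M)$, we consider the flow
\begin{equation}\label{E-flow}
\dot u=\log f(\chi_u)-\psi.
\end{equation}
Smooth solutions are always understood to be admissible. For smooth admissible initial data, Phong-T\^o \cite{PT} proved that \eqref{E-flow} has a solution for all time, which converges after normalization.

When $f=\sigma_n^{1/n}$, \eqref{E-flow} is the potential form of a twisted K\"ahler-Ricci or Chern-Ricci flow. In this case the flow is known to smooth rough data, a property which is used to continue it through singularities. After the work of Chen-Tian-Zhang \cite{CTZ}, Song-Tian \cite{ST} and Sz\'ekelyhidi-Tosatti \cite{SzT}, Guedj-Zeriahi \cite{GZ} proved that on a K\"ahler manifold every potential with zero Lelong numbers becomes smooth instantly. Di Nezza-Lu \cite{DL} studied uniqueness and data with positive Lelong numbers. For Hermitian manifolds see T\^o \cite{To} and Dang \cite{Dang}.

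These results rest on the Aubin-Yau estimate of $\triangle u$, which needs no gradient bound. For the Hessian operators with $1<m<n$, the second order estimate of Hou-Ma-Wu \cite{HMW} involves $\sup|\nabla u|^2$, and the gradient is then bounded by the blow-up argument of Dinew-Ko\l odziej \cite{DK}; see Sz\'ekelyhidi \cite{Sz} for general $f$. The parabolic estimates in \cite{PT} follow this scheme and depend on the derivatives of the initial data. The direct gradient estimate of Guo-Song \cite{GS} asks for a Lipschitz right hand side, and so it cannot be applied on a time slice, where only a bound for $\dot u$ is at hand. Recently Sun \cite{Sun} studied the Cauchy-Dirichlet problem for Hessian flows, with smooth data and in the pluripotential sense. Y. Fang \cite{Fang} proved that bounded solutions of the elliptic Hessian equation are smooth; see also Badiane-Lu-Zeriahi \cite{BLZ} for $m=n$. To our knowledge the following problem has remained open for $1<m<n$, even for continuous initial data.

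\medskip
{\bf Problem:} Which initial potentials are smoothed by \eqref{E-flow}, and how long does it take?
\medskip

We answer both questions. Call an upper semicontinuous function $v:M\to[-\infty,\infty)$, $v\not\equiv-\infty$, \emph{weakly admissible} if $\chi_\xi(x)\in\overline\Gamma$ whenever $\xi$ is smooth and $v-\xi$ has a finite local maximum at $x$. We write $f(\chi_v)\geq\rho$ if in addition $f(\chi_\xi)(x)\geq\rho(x)$ at all such points. For $\Gamma=\Gamma_m$ and $\chi=\omega$, the weakly admissible functions are the $(\omega,m)$-subharmonic functions.

\begin{theo}\label{T-main}
Let $u_0$ be weakly admissible. Then \eqref{E-flow} has a smooth solution on $M\times(0,\infty)$ which tends to $u_0$ in $L^1$ as $t\to0$ if and only if
\[
\int_Me^{-pu_0}\omega^n<\infty\quad\text{for every }p>0.
\]
If $u_0$ is bounded, exactly one such solution is bounded near $t=0$. If $u_0$ is continuous, this solution tends to $u_0$ uniformly.
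\end{theo}

Every weakly admissible $u_0$ is a decreasing limit of smooth admissible functions (Lemma \ref{L-approx}). The solutions starting from these functions decrease to a limit $u$, with values in $[-\infty,\infty)$, which depends only on $u_0$. We call $u$ the \emph{maximal flow} of $u_0$. Set
\begin{equation}\label{E-T}
\begin{split}
T(u_0)=\inf\big\{s>0:\ &f(\chi_v)\geq b\,e^{-u_0/s}\text{ for some constant } b>0\\
&\text{and some bounded weakly admissible }v\big\},
\end{split}
\end{equation}
with $\inf\emptyset=\infty$, and set $c(u_0)=\sup\{p\geq0:e^{-pu_0}\in L^1\}$.

\begin{theo}\label{T-time}
Let $u$ be the maximal flow of a weakly admissible function $u_0$. Then $u(\cdot,t)$ is unbounded below for $0<t<T(u_0)$, and $u$ is a smooth solution of \eqref{E-flow} on $M\times(T(u_0),\infty)$. Moreover
\begin{equation}\label{E-c}
\frac1{c(u_0)}\leq T(u_0)\leq\frac n{c(u_0)}.
\end{equation}
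\end{theo}

For the Monge-Amp\`ere operator, Skoda's theorem gives $c(u_0)>0$, so every potential is smoothed eventually. This fails for every cone $\Gamma\neq\Gamma_n$; see Remark \ref{R-ex}. Condition \eqref{E-det} cannot be omitted from Theorem \ref{T-main}; see Remark \ref{R-quot}.

Both theorems depend on two {\it a priori} estimates which are interior in time. We prove them for the more general equation
\begin{equation}\label{E-flow2}
\dot u=\log f(\chi_u)-\psi(x,u),\qquad\psi\in C^\infty(M\times\R).
\end{equation}
The dependence of constants on $M,\omega,\chi,f,\psi$ will not be displayed.

\begin{theo}\label{T-lap}
Let $u$ be a smooth solution of \eqref{E-flow2} on $M\times[t_1,t_2]$, where $0<t_2-t_1\leq1$, and suppose that $|u|,|\dot u|\leq N$. Then
\begin{equation}\label{E-lap}
\sup_M|\p\bar\p u|(\cdot,t_2)\leq C(N)\Big(\sup_{M\times[t_1,t_2]}|\nabla u|^2+(t_2-t_1)^{-n}\Big).
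\end{equation}
\end{theo}

\begin{theo}\label{T-grad}
Let $u$ be a smooth solution of \eqref{E-flow2} on $M\times[0,\tau]$ with $|u|\leq N$. Then for every $\ve>0$,
\begin{equation}\label{E-grad}
|\nabla u|\leq C(N,\ve)\quad\text{on }M\times[\ve,\tau].
\end{equation}
\end{theo}

As in \cite{SzT}, these estimates have an elliptic consequence. No monotonicity of $\psi$ is required. For $f=\sigma_m^{1/m}$ compare \cite{SzT,BLZ,Fang}.

\begin{cor}\label{C-ell}
Every continuous viscosity solution of $f(\chi_v)=e^{\psi(x,v)}$ on $M$ is smooth.
\end{cor}

The spatial part of the test function for Theorem \ref{T-lap} and the handling of the third order terms come from \cite{CW,HMW,Sz,STW,PT}. The new point is that \eqref{E-det} converts two of the good terms into a power of the largest eigenvalue, see \eqref{E-amgm}. This pays for a cutoff in time. The cost enters \eqref{E-lap} additively, so the estimate keeps the scaling needed for a blow-up on a well chosen time slice.

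The lower barrier in the proof of Theorem \ref{T-time} is adapted from \cite{GZ,DL}. For the converse we average the flow in time and exponentiate the average, which produces the subsolution in \eqref{E-T}. This argument needs neither Lelong numbers nor Skoda's theorem.

\section{Estimates of $\dot u$ and $\p\bar\p u$}
Let $u$ be a smooth solution of \eqref{E-flow2}. We denote the components of $\chi_u$ by $g_{i\bar j}$. Further subscripts denote covariant derivatives for the Chern connection of $\omega$. At a given point we use a unitary frame in which $g_{i\bar j}=\la_i\delta_{ij}$ and $\la_1\geq\cdots\geq\la_n$. Since $\Gamma\subset\Gamma_1$, we have $\la_1>0$ and $\la_1-\la_n\leq n\la_1$. Put
\[
F^i=\frac{f_i}f(\la),\qquad\cF=\sum_iF^i,\qquad\cL w=\sum_iF^iw_{i\bar i}-\dot w.
\]
The function $f$ is concave on the convex cone of Hermitian matrices with eigenvalues in $\overline\Gamma$, see \cite{CNS}. Together with homogeneity this gives, for $\alpha,\beta\in\overline\Gamma$,
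\begin{equation}\label{E-conc}
f(\alpha+\beta)\geq f(\alpha)+f(\beta),\qquad\sum_iF^i\la_i=1,\qquad\sum_iF^i\beta_{i\bar i}\geq\frac{f(\beta)}{f(\chi_u)}.
\end{equation}
Take $\beta=\operatorname{diag}(1/F^i)$ and use \eqref{E-det}. We obtain
\begin{equation}\label{E-prod}
\cF\geq n(F^1\cdots F^n)^{1/n}\geq\frac\gamma{f(\chi_u)}=\gamma e^{-\dot u-\psi}.
\end{equation}
Fix $\kappa>0$ with $\chi-\kappa\omega\in\Gamma$. If $w$ is admissible and independent of $t$, then \eqref{E-conc} gives
\begin{equation}\label{E-Lu}
\cL(w-u)\geq\dot u-1,\qquad\cL(-u)\geq\kappa\cF+\dot u-1.
\end{equation}

\begin{lemma}\label{L-dot}
If $u$ solves \eqref{E-flow2} on $M\times[0,\tau]$, $\tau\leq1$, and $|u|\leq N$, then $t|\dot u|\leq C(N)$.
\end{lemma}

\begin{proof}
Differentiating the equation in $t$ gives $\cL\dot u=\psi_u\dot u$, so $\cL(t\dot u)=(t\psi_u-1)\dot u$. Let $B=2+\sup_{M\times[-N,N]}|\psi_u|$. Suppose that $t\dot u+B(u(\cdot,0)-u)$ attains its maximum at a positive time. At that point, by \eqref{E-Lu},
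\[
0\geq(t\psi_u-1+B)\dot u-B,
\]
and so $\dot u\leq B$. Hence $t\dot u\leq B+4BN$ everywhere. Next suppose that $-t\dot u-u$ attains its maximum at a positive time. At that point, by \eqref{E-prod} and \eqref{E-Lu},
\[
0\geq\kappa\gamma e^{-\dot u-\psi}-B|\dot u|-1,
\]
and so $\dot u\geq-C$. Hence $-t\dot u\leq C+2N$ everywhere.
\end{proof}

We now prove Theorem \ref{T-lap}.

\begin{proof}
Let $K=1+\sup_{M\times[t_1,t_2]}|\nabla u|^2$, and let
\[
P=-\frac14\log\Big(1-\frac{|\nabla u|^2}{2K}\Big),\qquad H=e^{A(N-u)},
\]
where $A>0$ will be chosen later. Then $0\leq P\leq1$ and $1\leq H\leq e^{2AN}$. The function
\[
G=\log\la_1+P+H+n\log(t-t_1)
\]
attains its maximum over $M\times(t_1,t_2]$ at a point $(x_0,t_0)$. We claim that at this point
\begin{equation}\label{E-alt}
\la_1\leq CK\qquad\text{or}\qquad(t_0-t_1)^n\la_1\leq C.
\end{equation}
This implies $(t_2-t_1)^n\la_1(\cdot,t_2)\leq C((t_2-t_1)^nK+1)$, and \eqref{E-lap} follows. To prove \eqref{E-alt} we may assume $\la_1\geq K\geq1$. All computations below are at $(x_0,t_0)$. By \eqref{E-prod} we have $\cF\geq1/C$.

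Since $\la_1$ need not be smooth, we replace it by a Rayleigh quotient. Choose a local $(1,0)$ vector field $V$, independent of $t$, such that at $x_0$
\[
V=e_1,\qquad\nabla_{\bar i}V=0,\qquad\nabla_iV=\sum_{k>1}a_i^ke_k,\quad\text{where } a_i^k=\frac{g_{1\bar ki}}{n\la_1}.
\]
Let $\mu=g_{i\bar j}V^i\overline{V^j}/|V|^2$. Then $\mu\leq\la_1$, with equality at $(x_0,t_0)$. So the function $\tilde G$, obtained from $G$ by replacing $\la_1$ with $\mu$, also has a local maximum there. We have $\mu_i=g_{1\bar1i}$, $\dot\mu=\dot u_{1\bar1}$, and
\begin{equation}\label{E-mu}
\begin{split}
\mu_{i\bar i}&=g_{1\bar1i\bar i}+\sum_{k>1}\Big(2\operatorname{Re}\big(g_{1\bar ki}\overline{a_i^k}\big)-(\la_1-\la_k)|a_i^k|^2\Big)\\
&\geq g_{1\bar1i\bar i}+\frac1{n\la_1}\sum_{k>1}|g_{1\bar ki}|^2.
\end{split}
\end{equation}
The difference $u_{i\bar jk}-u_{k\bar ji}$ is a contraction of the torsion with the components $u_{l\bar j}$, $1\leq l\leq n$. Differentiating this identity and its conjugate, and commuting the last two derivatives, we get
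\begin{equation}\label{E-comm}
|g_{i\bar11}-g_{1\bar1i}|\leq C\la_1,\qquad
|g_{1\bar1i\bar i}-g_{i\bar i1\bar1}|\leq C\sum_k|g_{1\bar ki}|+C\la_1.
\end{equation}

Let $0<\delta<1/2$ be a constant to be chosen later, and set
\[
I=\{i:F^1\leq\delta F^i\ \text{and}\ \la_i\geq-\delta\la_1\},\qquad\ell_i=\frac{g_{1\bar1i}}{\la_1},\qquad E=\sum_iF^i\la_i^2.
\]
If $i\in I$ then $\la_i<\la_1$, because $F^i\neq F^1$. If $i\notin I$ then $F^i<F^1/\delta$ or $\la_i^2>\delta^2\la_1^2$. In both cases
\begin{equation}\label{E-notI}
F^i\leq\frac E{\delta^2\la_1^2}\qquad\text{for }i\notin I.
\end{equation}
Apply $\nabla_{\bar1}\nabla_1$ to \eqref{E-flow2}. The standard formula for the second derivative of a function of the eigenvalues (see for example \cite{Sz}) gives
\[
\begin{split}
\dot u_{1\bar1}={}&\sum_iF^ig_{i\bar i1\bar1}+\sum_{i,k}(\log f)_{ik}\,g_{i\bar i1}\overline{g_{k\bar k1}}\\
&+\sum_{i\neq k}\frac{F^i-F^k}{\la_i-\la_k}|g_{i\bar k1}|^2-\big(\psi(x,u)\big)_{1\bar1},
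\end{split}
\]
where the quotient is a limit if $\la_i=\la_k$. By concavity the second sum, and each term of the third sum, is nonpositive. We keep only the terms with $i\in I$ and $k=1$. For these, by \eqref{E-comm},
\[
\frac{F^i-F^1}{\la_1-\la_i}\cdot\frac{|g_{i\bar11}|^2}{\la_1}\geq\frac{1-\delta}{1+\delta}F^i\frac{|g_{i\bar11}|^2}{\la_1^2}\geq(1-2\delta)F^i|\ell_i|^2-CF^i|\ell_i|.
\]
We also have $|(\psi(x,u))_{1\bar1}|\leq C(K+\la_1)\leq C\la_1\cF$. The terms with $k>1$ in \eqref{E-comm} are absorbed by the last sum in \eqref{E-mu}, at the cost of $C\la_1$. It follows that
\begin{equation}\label{E-1}
\cL\log\mu\geq-2\delta\sum_{i\in I}F^i|\ell_i|^2-\sum_{i\notin I}F^i|\ell_i|^2-C_1\sum_iF^i|\ell_i|-C_1\cF,
\end{equation}
where $C_1=C_1(N)$ does not depend on $\delta$ or $A$.

Next we treat $P$. Differentiating \eqref{E-flow2} once gives
\[
\Big|\dot u_k-\sum_iF^iu_{i\bar ik}\Big|\leq C\sqrt K\,\cF,
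\]
and commuting derivatives gives
\[
|u_{ki\bar i}-u_{i\bar ik}|+|u_{\bar ki\bar i}-u_{i\bar i\bar k}|\leq C(|\la_i|+\sqrt K).
\]
Since $|u_{i\bar i}-\la_i|\leq C$, we obtain
\[
\cL|\nabla u|^2\geq\sum_iF^i\big(u_{i\bar i}^2-C\sqrt K|\la_i|\big)-CK\cF\geq\frac12E-CK\cF.
\]
Thus, after increasing $C_1$,
\begin{equation}\label{E-2}
\begin{split}
\cL P&=\frac{\cL|\nabla u|^2}{4(2K-|\nabla u|^2)}+4\sum_iF^i|P_i|^2\\
&\geq\frac E{16K}+4\sum_iF^i|P_i|^2-C_1\cF.
\end{split}
\end{equation}
For $H$ we have, by \eqref{E-Lu},
\begin{equation}\label{E-3}
\cL H\geq A^2H\sum_iF^i|u_i|^2+\kappa AH\cF-(1+N)AH.
\end{equation}

Since $\nabla\tilde G=0$, we have $\ell_i=AHu_i-P_i$. Hence
\begin{equation}\label{E-4}
\begin{split}
|\ell_i|^2&\leq2|P_i|^2+2A^2H^2|u_i|^2,\\
C_1|\ell_i|&\leq|P_i|^2+\tfrac12A^2H|u_i|^2+C_1^2H.
\end{split}
\end{equation}
We now choose
\[
A=\frac{(C_1+1)^2}\kappa,\qquad\delta=\frac18e^{-2AN}.
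\]
Add \eqref{E-1}, \eqref{E-2} and \eqref{E-3}, and insert \eqref{E-4}. The total coefficient of each $F^i|P_i|^2$ is positive, and that of $\cF$ is at least $1$. For $i\in I$ the coefficient of $F^i|u_i|^2$ is $\frac12A^2H-4\delta A^2H^2\geq0$. For $i\notin I$ we use $|u_i|^2\leq K$ and \eqref{E-notI}. We arrive at
\begin{equation}\label{E-5}
0\geq\cL\tilde G\geq\Big(\frac1{16K}-\frac{C_2K}{\la_1^2}\Big)E+\cF-C_2-\frac n{t_0-t_1},
\end{equation}
with $C_2=C_2(N)$.

If $\la_1^2\leq32C_2K^2$, the first alternative in \eqref{E-alt} holds. Otherwise the first term on the right of \eqref{E-5} is at least $E/(32K)\geq F^1\la_1/32$. The arithmetic-geometric mean inequality and \eqref{E-prod} then give
\begin{equation}\label{E-amgm}
\frac{C_2+n}{t_0-t_1}\geq\frac{\la_1}{32}F^1+\sum_{i>1}F^i\geq n\Big(\frac{\la_1}{32}F^1\cdots F^n\Big)^{1/n}\geq\frac{\la_1^{1/n}}C.
\end{equation}
This is the second alternative in \eqref{E-alt}.
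\end{proof}

\section{Estimate of the gradient}
We use the Liouville theorem of Sz\'ekelyhidi \cite[Theorem 20]{Sz}, which is due to Dinew-Ko\l odziej \cite{DK} for $\Gamma=\Gamma_m$. It concerns a bounded, globally Lipschitz function $v$ on $\C^n$. Suppose that, for all $C^2$ functions $\xi$, we have $\ddb\xi\in\overline\Gamma$ at each local maximum of $v-\xi$, and $\ddb\xi\notin\Gamma$ at each local minimum of $v-\xi$. Then $v$ is constant.

We prove Theorem \ref{T-grad}.

\begin{proof}
By translation in time we may assume $\tau\leq1$. Fix $\ve\in(0,1)$. By Lemma \ref{L-dot} we have $|\dot u|\leq C(N,\ve)$ for $t\geq\ve$. It suffices to prove that
\[
(t-\ve)^n(1+|\nabla u|^2)\leq C(N,\ve)\quad\text{on }M\times[\ve,\tau],
\]
because this gives \eqref{E-grad} with $2\ve$ in place of $\ve$.

Suppose that there is a sequence of solutions $u_j$, with $|u_j|\leq N$, for which the maximum of this quantity tends to infinity. Let the maximum be attained at $(x_j,t_j)$, and put $R_j^2=1+|\nabla u_j|^2(x_j,t_j)$. Then $R_j\to\infty$, and $(t_j-\ve)^{-n}\leq R_j^2$ for large $j$. By the choice of $(x_j,t_j)$,
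\[
|\nabla u_j|^2\leq2^nR_j^2\quad\text{on }M\times\Big[\frac{\ve+t_j}2,\,t_j\Big].
\]
Apply Theorem \ref{T-lap} on this interval. At time $t_j$ we obtain
\begin{equation}\label{E-slice}
|\nabla u_j|\leq R_j,\qquad|\p\bar\p u_j|\leq CR_j^2,\qquad f(\chi_{u_j})\leq C.
\end{equation}

Passing to a subsequence, we may assume $x_j\to x_\infty$. Take holomorphic coordinates in which $\omega$ is Euclidean at $x_\infty$, and set
\[
v_j(z)=u_j(x_j+z/R_j,\,t_j).
\]
These functions are defined on balls which exhaust $\C^n$. They are uniformly bounded, and by \eqref{E-slice} so are their gradients and Euclidean Laplacians. Hence a subsequence converges in $C^1_{loc}$ to a bounded Lipschitz function $v$ with $|\nabla v(0)|=1$. In these coordinates the matrix $R_j^{-2}(\chi_{u_j})_{k\bar l}$ differs from $(v_j)_{k\bar l}$ by $O(R_j^{-2})$.

Suppose that $v-\xi$ has a local extremum at $z_0$. Adding $\pm|z-z_0|^4$ to $\xi$, we may assume that it is strict. Then $v_j-\xi$ has an extremum of the same kind at points $z_j\to z_0$. At a maximum, admissibility of $u_j$ gives $\ddb\xi(z_0)\in\overline\Gamma$. At a minimum, $\ddb\xi(z_0)\in\Gamma$ would give $f(\chi_{u_j})\geq R_j^2/C$ at the corresponding points, against \eqref{E-slice}. The Liouville theorem now says that $v$ is constant. This contradicts $|\nabla v(0)|=1$.
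\end{proof}

\section{Higher order estimates and approximation}

\begin{lemma}\label{L-high}
Let $u$ be a smooth solution of \eqref{E-flow2} on $M\times[0,\tau]$ with $|u|\leq N$. Then for every $k$ and every $\ve>0$,
\[
\|u\|_{C^k(M\times[\ve,\tau])}\leq C(N,\ve,k).
\]
Moreover, on $M\times[\ve,\tau]$ the eigenvalues of $\chi_u$ lie in a compact subset of $\Gamma$ which depends only on $N$ and $\ve$.
\end{lemma}

\begin{proof}
Lemma \ref{L-dot}, Theorem \ref{T-grad} and Theorem \ref{T-lap} bound $\dot u$, $\nabla u$ and $\p\bar\p u$ for $t\geq\ve/2$. Since $f(\chi_u)=e^{\dot u+\psi}$ and $f=0$ on $\p\Gamma$, the eigenvalues stay in a compact subset of $\Gamma$. So $\cL$ is uniformly parabolic. The Krylov-Safonov estimate \cite{Lie}, applied to $\cL\dot u=\psi_u\dot u$, bounds a H\"older norm of $\dot u$ for $t\geq3\ve/4$.

On each such time slice, $u$ solves a concave uniformly elliptic equation with H\"older right hand side, and $\p\bar\p u$ is bounded. The estimate of Tosatti-Wang-Weinkove-Yang \cite[Theorem 1.2]{TWWY} then bounds $u(\cdot,t)$ in $C^{2,\alpha}(M)$. Since $\dot u$ is bounded, interpolation shows that the second spatial derivatives are H\"older continuous in $t$ as well. The remaining estimates follow by differentiating the equation and applying interior Schauder theory.
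\end{proof}

By short time existence and Lemma \ref{L-high}, a solution of \eqref{E-flow2} with smooth admissible initial data continues as long as it stays bounded.

The next lemma is known for $(\omega,m)$-subharmonic functions \cite{LN,KN2}. Our proof uses the same penalization, which is due to Berman \cite{Be}.

\begin{lemma}\label{L-approx}
Every weakly admissible function $u_0$ is the pointwise limit of a decreasing sequence of smooth admissible functions.
\end{lemma}

\begin{proof}
We may assume $u_0\leq0$. It is enough to find, for each continuous $h_0>u_0$, a smooth admissible function lying strictly between $u_0$ and $h_0$. The sequence is then chosen inductively.

Fix a smooth $h$ with $u_0\leq h<h_0$, and let $\beta>0$. Run \eqref{E-flow2} from $0$ with $\psi=\beta(u-h)$. Large positive and negative constants are barriers, and $|\dot u|\leq Ce^{-\beta t}$ by the maximum principle. By Lemma \ref{L-high} the flow converges to a smooth admissible solution of
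\[
f(\chi_v)=e^{\beta(v-h)}.
\]
At a maximum point of $v-h$ we have $\chi_v\leq\chi_h\leq C\omega$. Hence $v\leq h+C/\beta$ on $M$, with $C$ independent of $\beta$.

Let $0<\delta<1$. At a maximum point of $(1-\delta)u_0-v$, the function $\xi=v/(1-\delta)$ satisfies $\chi_\xi\in\overline\Gamma$. Since $\chi_v=\delta\chi+(1-\delta)\chi_\xi$, we get $f(\chi_v)\geq\delta f(\chi)$, and so $v\geq h-C_\delta/\beta$ at that point. Therefore, on all of $M$,
\[
u_0-v\leq(1-\delta)u_0-v\leq\delta\sup|h|+C_\delta/\beta.
\]
Choose $\delta$ small and then $\beta$ large, and add a small constant to $v$.
\end{proof}

We can now prove Corollary \ref{C-ell}. Here a continuous function $v$ is called a viscosity solution if it is weakly admissible, $f(\chi_v)\geq e^{\psi(x,v)}$, and $f(\chi_\xi)\leq e^{\psi(x,v)}$ at every local minimum of $v-\xi$ at which $\chi_\xi\in\Gamma$.

\begin{proof}
By Lemma \ref{L-approx} and Dini's theorem there are smooth admissible $v_j$ with $\sup|v_j-v|<\ve_j\to0$. Let $u_j$ solve \eqref{E-flow2} with initial value $v_j$. Fix $\Lambda>\sup|\psi_u|$, the supremum being taken over $|u|\leq\sup|v|+1$. For large $j$ we claim that
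\[
|u_j-v|<\ve_je^{\Lambda t}
\]
for all $t\leq1$ in the interval of existence. Suppose that equality first occurs at $(x,t)$, say with $u_j=v+\ve_je^{\Lambda t}$. Then $v-u_j(\cdot,t)$ has a minimum at $x$, and
\[
\Lambda\ve_je^{\Lambda t}\leq\dot u_j\leq\psi(x,v)-\psi(x,u_j)<\Lambda\ve_je^{\Lambda t},
\]
which is impossible. The other sign is excluded in the same way. Thus $u_j$ exists on $[0,1]$ and $u_j(\cdot,1)\to v$ uniformly. By Lemma \ref{L-high} the convergence is smooth.
\end{proof}

\section{The smoothing time and the initial value problem}
In this section $\psi=\psi(x)$. Adding a constant to a solution gives a solution, and the maximum principle preserves the order of smooth solutions. With $C_0=\sup|\log f(\chi)-\psi|$, it also shows that every smooth solution $w$ satisfies
\begin{equation}\label{E-C0}
\inf_Mw(\cdot,s)-C_0(t-s)\leq w(\cdot,t)\leq\sup_Mw(\cdot,s)+C_0(t-s),\qquad t\geq s.
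\end{equation}

Fix a weakly admissible $u_0$ and smooth admissible functions $u_{0,j}$ decreasing to $u_0$. The solutions $u_j$ starting from $u_{0,j}$ exist for all time and decrease to the maximal flow $u$. If $u'_{0,k}$ is another such sequence, then by compactness $u'_{0,k}\leq u_{0,j}+\ve$ for given $j,\ve$ and all large $k$. So $u$ does not depend on the sequence.

We begin with the barrier adapted from \cite{GZ,DL}.

\begin{lemma}\label{L-bar}
Let $w$ be a smooth solution of \eqref{E-flow} on $M\times[0,s]$ with initial value $w_0$. Let $v\leq0$ be bounded and weakly admissible, with $f(\chi_v)\geq be^{-w_0/s}$ for some $b>0$. Then
\[
w\geq\Big(1-\frac ts\Big)w_0+\frac tsv+t\log t-Ct,\qquad C=2+\sup\psi-\log(b/s).
\]
\end{lemma}

\begin{proof}
The right side minus the left side is upper semicontinuous and vanishes at $t=0$. Suppose that it has a positive maximum at $(x,t)$, so that $t>0$. Define the smooth function $\xi$ by $w(\cdot,t)=(1-t/s)w_0+(t/s)\xi$. Then $v-\xi$ has a maximum at $x$. By \eqref{E-conc}, at $(x,t)$,
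\[
\dot w\geq\log\Big(\frac tsf(\chi_\xi)\Big)-\psi\geq\log t+\log(b/s)-\frac{w_0}s-\psi.
\]
On the other hand, differentiating in $t$ at the maximum gives
\[
\dot w\leq-\frac{w_0}s+\log t+1-C.
\]
These two inequalities contradict the choice of $C$.
\end{proof}

We shall twice use the following stability property. Suppose that $v_j$ are smooth, admissible and uniformly bounded, and that
\begin{equation}\label{E-vj}
f(\chi_{v_j})\geq be^{-u_{0,j}/s}
\end{equation}
with $b>0$ independent of $j$. Then $T(u_0)\leq s$. To see this, let $v(x)=\limsup_{j\to\infty,\,y\to x}v_j(y)$, which is bounded and upper semicontinuous. If $v-\xi$ has a strict local maximum at $x$, then along a subsequence $v_j-\xi$ has local maxima at points $y_j\to x$. At these points $\chi_\xi\in\Gamma$ and $f(\chi_\xi)\geq be^{-u_{0,k}/s}$ for $j\geq k$. Letting $j\to\infty$ and then $k\to\infty$, we find that $v$ is weakly admissible and $f(\chi_v)\geq be^{-u_0/s}$.

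We now prove Theorem \ref{T-time}.

\begin{proof}
Let $s,b,v$ be as in \eqref{E-T}, normalized by $v\leq0$. Since $u_{0,j}\geq u_0$, Lemma \ref{L-bar} applies to each $u_j$ and gives
\begin{equation}\label{E-low}
u_j\geq\Big(1-\frac ts\Big)u_{0,j}+t\log t-Ct,\qquad0\leq t\leq s,
\end{equation}
with $C$ independent of $j$. In particular $u_j(\cdot,s)$ is uniformly bounded below. By \eqref{E-C0} and $u_j\leq u_1$, the functions $u_j$ are uniformly bounded on $M\times[s,\tau]$ for each $\tau>s$. By Lemma \ref{L-high} they converge smoothly to a solution on $M\times(s,\infty)$. This proves smoothness for $t>T(u_0)$.

Conversely, suppose that $u(\cdot,\tau)$ is bounded below for some $\tau>0$. We show that $T(u_0)\leq\tau$. After subtracting a constant we may assume that $u_j\leq0$ on $M\times[0,\tau]$ for all $j$. Let $\cL$ be the linearized operator at $u_j$. By \eqref{E-Lu},
\[
\cL(t\dot u_j+u_{0,j}-u_j-t)\geq0,
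\]
and so $t\dot u_j\leq u_j-u_{0,j}+t$. This says that $(u_j-u_{0,j})/t-\log t$ is nonincreasing in $t$. Hence for $0<t\leq\tau$,
\begin{equation}\label{E-mono}
u_j(\cdot,t)\geq\Big(1-\frac t\tau\Big)u_{0,j}+\frac t\tau u_j(\cdot,\tau)+t\log\frac t\tau\geq u_{0,j}-C.
\end{equation}
Consider the time averages
\[
\bar u_j=\frac1\tau\int_0^\tau u_j(\cdot,t)\,dt.
\]
They are admissible, and $u_{0,j}-C\leq\bar u_j\leq0$ by \eqref{E-mono}. Since $\log f$ is concave,
\begin{equation}\label{E-avg}
\log f(\chi_{\bar u_j})\geq\frac1\tau\int_0^\tau(\dot u_j+\psi)\,dt\geq-\frac{u_{0,j}}\tau-C.
\end{equation}
Let $s>\tau$, and put
\[
\ve=\frac1\tau-\frac1s,\qquad\theta_j=e^{\ve\bar u_j}\in(0,1],\qquad v_j=\frac{\theta_j}\ve.
\]
The functions $v_j$ are uniformly bounded, and $\chi_{v_j}\geq(1-\theta_j)\chi+\theta_j\chi_{\bar u_j}$. So they are admissible, and by \eqref{E-conc} and \eqref{E-avg},
\[
f(\chi_{v_j})\geq\theta_jf(\chi_{\bar u_j})\geq b\,e^{\ve u_{0,j}-u_{0,j}/\tau}=b\,e^{-u_{0,j}/s}.
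\]
This is \eqref{E-vj}. Hence $T(u_0)\leq s$ for every $s>\tau$, as required.

It remains to prove \eqref{E-c}. If $\tau>T(u_0)$, then $u(\cdot,\tau)$ is bounded and \eqref{E-avg} holds. Symmetry, concavity and homogeneity give $f\leq C\sigma_1$. By Gauduchon's theorem \cite{Ga} there is a smooth positive volume form $d\nu$ with $\int_M\triangle w\,d\nu=0$ for all smooth $w$. Therefore
\begin{equation}\label{E-int}
\int_Me^{-u_{0,j}/\tau}d\nu\leq C\int_M(\operatorname{tr}_\omega\chi+\triangle\bar u_j)\,d\nu=C\int_M\operatorname{tr}_\omega\chi\,d\nu.
\end{equation}
By monotone convergence $c(u_0)\geq1/\tau$. This gives the first inequality in \eqref{E-c}.

Now let $s>n/c(u_0)$. The densities $\rho_j=e^{-nu_{0,j}/s}$ have a uniform positive lower bound, and they are bounded in $L^q$ for some $q>1$. By Tosatti-Weinkove \cite{TW} there are constants $b_j>0$ and smooth functions $v_j$ with
\[
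(\kappa\omega+\ddb v_j)^n=b_j\rho_j\omega^n,\qquad\kappa\omega+\ddb v_j>0,\qquad\sup v_j=0.
\]
For such densities $1/b_j$ and $\|v_j\|_{L^\infty}$ are uniformly bounded, by Ko\l odziej-Nguyen \cite{KN1}; see also \cite[Section 2.3]{GS}. Since $\chi-\kappa\omega\in\Gamma$, \eqref{E-conc} and \eqref{E-det} give
\[
f(\chi_{v_j})\geq f(\kappa\omega+\ddb v_j)\geq\gamma b_j^{1/n}e^{-u_{0,j}/s}.
\]
So \eqref{E-vj} holds, and $T(u_0)\leq s$.
\end{proof}

Finally we prove Theorem \ref{T-main}.

\begin{proof}
We need a form of Hartogs' lemma. If $w_k$ are smooth admissible functions and $h$ is smooth, then
\begin{equation}\label{E-Hart}
\|(w_k-h)^+\|_{L^1}\to0\quad\Longrightarrow\quad\sup_M(w_k-h)^+\to0.
\end{equation}
Indeed $\triangle(w_k-h)\geq-C$. So the local maximum principle \cite[Theorem 9.20]{GT} bounds the supremum by $Cr^{-2n}\|(w_k-h)^+\|_{L^1}+Cr^2$ for every small $r>0$.

Suppose that $c(u_0)=\infty$. By Theorem \ref{T-time}, $T(u_0)=0$ and the maximal flow $u$ is smooth for $t>0$. Since $u\leq u_j$ for all $j$, we have $\limsup_{t\to0}u(\cdot,t)\leq u_0$. Letting $j\to\infty$ in \eqref{E-low} gives $\liminf_{t\to0}u(\cdot,t)\geq u_0$. The same two bounds allow dominated convergence, so $u(\cdot,t)\to u_0$ in $L^1$. If $u_0$ is bounded, they show that $u$ is bounded near $t=0$. If $u_0$ is continuous, then $u_{0,j}\to u_0$ uniformly, and they show that $u(\cdot,t)\to u_0$ uniformly.

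Conversely, let $w$ be a smooth solution on $M\times(0,\infty)$ which tends to $u_0$ in $L^1$. By \eqref{E-Hart}, $\sup_M(w(\cdot,\ve)-u_{0,j})^+\to0$ as $\ve\to0$. Comparing $w(\cdot,t+\ve)$ with $u_j(\cdot,t)$ and letting $\ve\to0$, we get $w\leq u_j$ for every $j$. Thus $w\leq u$, and $u(\cdot,t)$ is bounded below for each $t>0$. By Theorem \ref{T-time}, $T(u_0)=0$ and $c(u_0)=\infty$.

Assume in addition that $u_0$ is bounded and that $w$ is bounded near $t=0$. Apply Lemma \ref{L-bar} to $w(\cdot,\cdot+\ve)$, with $s=1$, $v=0$ and a constant $b$ independent of $\ve$. Letting $\ve\to0$, we obtain for $0<t\leq1$
\begin{equation}\label{E-uni}
u_0\leq w(\cdot,t)+\eta(t)\quad\text{almost everywhere},\qquad\eta(t)=Ct-t\log t.
\end{equation}
Now use \eqref{E-Hart} with $w_k=u_{0,k}$ and $h=w(\cdot,t)+\eta(t)$, and compare the solutions starting from these functions. This gives $u(\cdot,\tau)\leq w(\cdot,t+\tau)+\eta(t)$ for all $\tau>0$. Letting $t\to0$, we get $u\leq w$. Hence $w=u$.
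\end{proof}

\begin{rmk}
Suppose that $f=\sigma_m^{1/m}$ and that $\omega$ and $\chi$ are closed. Then $\int_Mf(\chi_{\bar u_j})^m\omega^n$ is independent of $j$. Using this in place of \eqref{E-int}, we get $T(u_0)\geq m/c(u_0)$. For $m=n$ this gives $T(u_0)=n/c(u_0)$; compare \cite{DL}, where the normalizations are different.
\end{rmk}

\begin{rmk}\label{R-ex}
Take coordinates $z$ in which $\omega$ is Euclidean at the origin, a cutoff function $\zeta$ equal to $1$ near the origin, and a small $a>0$.

For $u_0=a\zeta\log|z|^2$ we have $T(u_0)=a$, for every $f$. Indeed $c(u_0)=n/a$, so $T(u_0)\leq a$. If $v$ were as in \eqref{E-T} with $s<a$, then $\triangle v\geq r^{-2a/s}/C$ on $\{|z|<r\}$ in the viscosity sense, for all small $r$. The maximum principle would give $v(0)\leq\sup v-r^{2-2a/s}/C$, which is impossible as $r\to0$. So the upper bound in \eqref{E-c} is attained.

If $\Gamma\neq\Gamma_n$, then $(1,\dots,1,0)\in\Gamma$, and hence $u_0=-a\zeta(\log|z|^2)^2$ is weakly admissible. Here $c(u_0)=0$, so the maximal flow is unbounded for all time.
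\end{rmk}

\begin{rmk}\label{R-quot}
The operator $f=\sigma_n/\sigma_{n-1}$ on $\Gamma_n$ satisfies all our hypotheses except \eqref{E-det}. Let $M$ be a flat product of elliptic curves, with $\chi=\omega$ and $\psi=0$. Let $u_0=u_0(z^1)$ be a bounded discontinuous $\omega$-plurisubharmonic function. Suppose that a smooth solution $w$ is bounded near $t=0$ and tends to $u_0$ in $L^1$. Every admissible function $h$ of $z^1$ alone has $f(\chi_h)\leq1$, so it is a supersolution. Letting $h$ decrease to $u_0$ and using \eqref{E-Hart}, we get $w\leq u_0$. The proof of \eqref{E-uni} does not use \eqref{E-det}, and by the sub-mean value property that inequality holds everywhere. So $w(\cdot,t)\to u_0$ uniformly, which is impossible.
\end{rmk}

Two questions are not settled here. We have proved uniqueness only among solutions that are bounded near $t=0$. We have also not studied the regularity of the maximal flow before the time $T(u_0)$. For the Monge-Amp\`ere operator the flow is then smooth outside an analytic set \cite{DL,Dang}, and it is natural to ask whether, for general $f$ and finite $T(u_0)$, it is smooth wherever it is locally bounded.

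\begin{thebibliography}{99}
\bibitem{BLZ} P. Badiane, C. H. Lu, A. Zeriahi, \emph{Complex Monge-Amp\`ere equations on Hermitian manifolds: from bounded to smooth solutions}, arXiv:2610.06473.
\bibitem{Be} R. Berman, \emph{From Monge-Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019).
\bibitem{CNS} L. Caffarelli, L. Nirenberg, J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations III}, Acta Math. 155 (1985).
\bibitem{CTZ} X. X. Chen, G. Tian, Z. Zhang, \emph{On the weak K\"ahler-Ricci flow}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem{CW} K.-S. Chou, X.-J. Wang, \emph{A variational theory of the Hessian equation}, Comm. Pure Appl. Math. 54 (2001).
\bibitem{Dang} Q.-T. Dang, \emph{Singularities of the Chern-Ricci flow}, arXiv:2305.16461.
\bibitem{DL} E. Di Nezza, C. H. Lu, \emph{Uniqueness and short time regularity of the weak K\"ahler-Ricci flow}, Adv. Math. 305 (2017).
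\bibitem{DK} S. Dinew, S. Ko\l odziej, \emph{Liouville and Calabi-Yau type theorems for complex Hessian equations}, Amer. J. Math. 139 (2017).
\bibitem{Fang} Y. Fang, \emph{Smoothness of bounded solutions to complex Hessian equations on compact Hermitian manifolds}, arXiv:2610.06719.
\bibitem{Ga} P. Gauduchon, \emph{Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris 285 (1977).
\bibitem{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.
\bibitem{GZ} V. Guedj, A. Zeriahi, \emph{Regularizing properties of the twisted K\"ahler-Ricci flow}, J. Reine Angew. Math. 729 (2017).
\bibitem{GPT} B. Guo, D. H. Phong, F. Tong, \emph{On $L^\infty$ estimates for complex Monge-Amp\`ere equations}, Ann. of Math. 198 (2023).
\bibitem{GS} B. Guo, J. Song, \emph{Stability and gradient estimates for fully nonlinear elliptic equations on Hermitian manifolds}, arXiv:2609.39726.
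\bibitem{HMW} Z. Hou, X.-N. Ma, D. Wu, \emph{A second order estimate for complex Hessian equations on a compact K\"ahler manifold}, Math. Res. Lett. 17 (2010).
\bibitem{KN1} S. Ko\l odziej, N. C. Nguyen, \emph{Weak solutions to the complex Monge-Amp\`ere equation on Hermitian manifolds}, Contemp. Math. 644 (2015).
\bibitem{KN2} S. Ko\l odziej, N. C. Nguyen, \emph{Weak solutions of complex Hessian equations on compact Hermitian manifolds}, Compos. Math. 152 (2016).
\bibitem{Lie} G. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.
\bibitem{LN} C. H. Lu, V.-D. Nguyen, \emph{Degenerate complex Hessian equations on compact K\"ahler manifolds}, Indiana Univ. Math. J. 64 (2015).
\bibitem{PT} D. H. Phong, T. D. T\^o, \emph{Fully non-linear parabolic equations on compact Hermitian manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).
\bibitem{ST} J. Song, G. Tian, \emph{The K\"ahler-Ricci flow through singularities}, Invent. Math. 207 (2017).
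\bibitem{Sun} H. Sun, \emph{The Cauchy-Dirichlet problem for complex Hessian flows: from a priori estimates to pluripotential theory}, arXiv:2606.19713.
\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. 109 (2018).
\bibitem{SzT} G. Sz\'ekelyhidi, V. Tosatti, \emph{Regularity of weak solutions of a complex Monge-Amp\`ere equation}, Anal. PDE 4 (2011).
\bibitem{STW} G. Sz\'ekelyhidi, V. Tosatti, B. Weinkove, \emph{Gauduchon metrics with prescribed volume form}, Acta Math. 219 (2017).
\bibitem{To} T. D. T\^o, \emph{Regularizing properties of complex Monge-Amp\`ere flows II: Hermitian manifolds}, Math. Ann. 372 (2018).
\bibitem{TWWY} V. Tosatti, Y. Wang, B. Weinkove, X. Yang, \emph{$C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex and almost complex geometry}, Calc. Var. Partial Differential Equations 54 (2015).
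\bibitem{TW} V. Tosatti, B. Weinkove, \emph{The complex Monge-Amp\`ere equation on compact Hermitian manifolds}, J. Amer. Math. Soc. 23 (2010).
\end{thebibliography}

\end{document}
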